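\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\def\M{{\bf M}}
\def\N{\mathcal N}
\def\e{\epsilon}
\def\dv{\operatorname{div}}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\newcommand{\step}[1]{\medskip\noindent{Step #1.}\ }

\begin{document}

\title[Bishop type bound]{\bf A Bishop type bound for geodesic balls under Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
If a complete $n$ dimensional Ricci flow has existed for time $T$, then a geodesic ball of any radius has at most a dimensional constant times the volume of a ball of the same radius in the hyperbolic space with Ricci curvature $-1/(2T)$. No curvature bound is assumed, and the growth rate is optimal. For ancient flows we show that the Euclidean Gaussian of the distance function has integral at most $1$, with equality only on Euclidean space.
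\end{abstract}
\maketitle

\section{Statement of result and proof}

Perelman's $\kappa$ non-collapsing theorem \cite{P} bounds volume ratios along a Ricci flow from below. The matching upper bound, known as $\kappa$ non-inflating, is due to Zhang \cite{Z} and, under a two-sided scalar curvature bound, to Chen and Wang \cite{CW}. In \cite{Z} the flow is compact, the radius is less than the square root of the elapsed time, the scalar curvature is bounded from above, and $\kappa$ depends on the initial metric. Bamler \cite[Theorem 8.1]{B} removed the last three restrictions. For a compact flow with $R\ge R_{\min}$ on $[T-r^2,T]$, he proved
\be\label{bamler}
|B(x,Ar,T)|_{g(T)}\le C(n,R_{\min}r^2)\,e^{\N(r^2)}e^{C_0A^2}r^n,\qquad A\ge1,
\ee
where $\N\le0$ is the pointed Nash entropy. As far as we know, this is the strongest general bound to date. For shrinking solitons see \cite{LW}, and see \cite{WW} for a sharp bound on their asymptotic volume ratio.

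In this note we find the optimal growth in the radius, which is that of the expanding hyperbolic solution. We also obtain an explicit $\kappa$ and a sharp inequality for ancient flows. The results hold on every complete flow, even if its curvature is unbounded.

We first fix notation. Throughout, $\M$ is a connected manifold of dimension $n\ge2$. A complete Ricci flow is a smooth solution of $\partial_tg=-2Ric$ all of whose time slices are complete. We write $d(x,y,t)$, $B(x,r,t)$, $|\cdot|_{g(t)}$ and $R$ for distance, balls, volume and scalar curvature, and $\omega_n$ for the volume of the Euclidean unit ball. Integrals with no measure shown are taken over $\M$ with the volume element of the time in question. The final time is $T$, and always $\tau=T-t$. Put $\Box=\partial_t-\Delta$ and $\Box^*=\partial_\tau-\Delta+R$. Let $K(z,t';y,t)$, $t<t'$, be the minimal heat kernel, and set $P_\tau\phi(z)=\int K(z,T;\cdot,t)\phi$.

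\begin{definition}
For a compactly supported probability measure $\mu$ on $\M$, let
\[
u_\mu(y,\tau)=\int K(z,T;y,t)\,d\mu(z),\qquad H_\mu(\tau)=-\int u_\mu\log u_\mu .
\]
The Nash entropy at $(x,T)$ is $\N(\tau)=H_{\delta_x}(\tau)-\frac n2\log(4\pi e\tau)$. The model volume $V_T(r)$ is the volume of a ball of radius $r$ in the $n$ dimensional hyperbolic space of sectional curvature $-1/(2(n-1)T)$.
\end{definition}

Several ingredients of the proof are borrowed. The gradient estimate (\ref{grad}) is of the type found by Flaim and Hupp \cite{FH}, and is dual to Topping's $\mathcal L$-optimal transport \cite{T}. The Poincar\'e inequality (\ref{poin}) is due to Hein and Naber \cite{HN}. For heat kernels, entropy and the vector heat equation without curvature bounds, see Kuwada and Philipowski \cite{KP} and Huang and Peng \cite{HP}. We include proofs in the form we need. The two main new estimates are the Hamilton--Jacobi inequality (\ref{HJ}), which sharpens the gradient bound for $\N$ in \cite[Theorem 5.9]{B}, and the flux estimate (\ref{flux}). The latter is an $L^1$ relative of the dimensional Wasserstein contraction in \cite{BGG}, \cite{KS}, with $n-1$ in place of $n$.

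\begin{theorem}\label{main}
Let $(\M,g(t))$, $t\in(0,T]$, be a complete Ricci flow, and let $x\in\M$.

(a). For all $r>0$,
\[
|B(x,r,T)|_{g(T)}\le 2\sqrt n\,\omega_n\Big(\sqrt{2nT}\,\sinh\frac r{\sqrt{2nT}}\Big)^n\le 2\sqrt n\,\omega_n\,r^n e^{r^2/(12T)} .
\]

(b). There is a constant $C_n$, depending only on $n$, such that for all $r>0$,
\[
|B(x,r,T)|_{g(T)}\le C_n\,e^{\N(\min\{r^2,T/2\})}\,V_T(r)\le C_nV_T(r).
\]

(c). If the flow is defined and complete on $(-\infty,T]$, then $|B(x,r,T)|_{g(T)}\le2\sqrt n\,\omega_nr^n$ for all $r>0$, and
\[
\int (4\pi s)^{-n/2}e^{-d(x,\cdot,T)^2/(4s)}\le1\qquad\text{for all } s>0 .
\]
Equality for one $s$ holds if and only if the flow is the static Euclidean space.

(d). Let $\partial_tg=-Ric+g$, $t\in[0,\infty)$, be a normalized K\"ahler Ricci flow of constant volume $V$ on a compact manifold of real dimension $n$. Then $|B(x,r,t)|_{g(t)}\le3\sqrt n\,\omega_nr^n$ for all $x$, all $r>0$ and all $t\ge t_0(n,V)$.
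\end{theorem}

{\it\noindent Remark 1. By (a), the theorem of \cite{Z} holds with $\kappa=3\sqrt n\,\omega_n$ and no curvature hypothesis; no $\kappa<\omega_n$ is possible. Applied on a time interval of length $r^2$, part (b) gives $|B(x,Ar,T)|_{g(T)}\le C(n)e^{\N(r^2/2)}e^{A\sqrt{(n-1)/2}}r^n$ in place of (\ref{bamler}). Balls in the flow $2(n-1)t\,g_{hyp}$ on hyperbolic space have volume exactly $V_T(r)$, so (b) is optimal at every radius up to the factor $C_n$. We do not know whether the exact inequality $|B(x,r,T)|_{g(T)}\le V_T(r)$ holds.}
\medskip

{\it\noindent Remark 2. On a compact manifold, (b) applied to the universal cover bounds the volume entropy $h(g(T))$ by $\sqrt{(n-1)/(2T)}$, which is sharp. Suppose that $n\ge3$ and that $\M$ also carries a metric $g_{hyp}$ of curvature $-1$. By \cite{BCG}, $h(g)^n|\M|_g\ge(n-1)^n|\M|_{g_{hyp}}$ for every metric $g$. Hence
\[
|\M|_{g(T)}\ge(2(n-1)T)^{n/2}|\M|_{g_{hyp}} .
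\]
If $R\ge-n(n-1)$ at $t=0$, the maximum principle gives $|\M|_{g(T)}\le(1+2(n-1)T)^{n/2}|\M|_{g(0)}$. So Schoen's conjectured inequality $|\M|_{g(0)}\ge|\M|_{g_{hyp}}$ holds for every such metric whose Ricci flow exists for all time.}
\medskip

\begin{proof}[Proof of part (a)]
In this part, constants $C$ may depend on the flow and on the compact time interval under consideration.

\step1 We collect the tools that replace a curvature bound. By Chen \cite[Corollary 2.3]{C}, every complete flow satisfies
\be\label{chen}
R\ge-\frac n{2t}.
\ee
Fix $t_1\in(0,T)$ and write $d=d(x,\cdot,t)$. The sets $\{d\le k\}\subset\M\times[t_1,T]$ are compact, since the slices are complete and nearby slices are uniformly close on compact sets. By \cite[Lemma 8.3(a)]{P}, $\Box d\ge-C$ on $\{d\ge1\}$, in the barrier sense and hence in the sense of distributions. Let $\zeta$ be smooth and nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The functions $\eta_k=\zeta^2((d+Ct)/k)$ have compact support and increase to $1$. For large $k$,
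\[
\Box\eta_k\le Ck^{-2},\qquad|\nabla\eta_k|^2\le Ck^{-2}\eta_k .
\]
Thus $\Box(\eta_kz)\le\eta_k\Box z+Ck^{-2}z$ at any positive spatial maximum of $\eta_kz$. We draw three consequences.

(i) {\it If $z$ is bounded above at $t_1$, and $\Box z\le-cz^2$ with $c>0$ wherever $z$ is large, then $z$ is bounded above.} Indeed, at a large maximum of $\eta_kz$ we get $c\eta_kz\le Ck^{-2}$.

(ii) {\it If $z$ is bounded above and $\Box z\le0$, then $z(\cdot,T)\le P_{T-t_1}(z(\cdot,t_1))$.} Suppose first that $z(\cdot,t_1)\le0$. For $\e>0$ and large $k$, the function $\eta_kz-\e(t-t_1)$ has no positive maximum, so $z\le0$. In general, subtract the heat solution with data $\max\{z(\cdot,t_1),-m\}$ and let $m\to\infty$. Taking $z=1$ shows that $P_\tau1=1$, so $u_\mu$ has mass $1$.

(iii) {\it Let $w$ be smooth on $\M\times[\tau_1,\tau_2]$, where $0<\tau_1<\tau_2<T$. If $|w|\le Cu_\mu$ and $\Box^*w\ge-Cu_\mu$, then $\Box^*w$ is integrable and $\int w\,\big|_{\tau_1}^{\tau_2}=\iint\Box^*w$.} To see this, put $v=Cu_\mu\pm w\ge0$. Then
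\[
\int\eta_kv\,\Big|_{\tau_1}^{\tau_2}=\iint(\eta_k\Box^*v-v\,\Box\eta_k)\ge\pm\iint\eta_k\Box^*w-Ck^{-2}.
\]
The plus sign and Fatou's lemma give integrability and one inequality. The minus sign gives the other.

Next, (\ref{chen}) and exhaustion by Dirichlet heat kernels give $\int K(\cdot,t';y,t)\le(t'/t)^{n/2}$. Let $U\subset\M$ be compact and let $\tau\in[\tau_1,\tau_2]$. Interior estimates bound $\sup_{z\in U}(K+|\nabla_zK|)(z,T;y,t)$ by a multiple of the integral of $K(\cdot,\cdot;y,t)$ over a fixed compact cylinder. This supremum is therefore bounded and integrable in $y$. In particular $u_\mu$ is bounded on $\M\times[\tau_1,\tau_2]$. If $\mu$ has a bounded density $u_0$ at time $T$, put $H_\mu(0)=-\int u_0\log u_0$. The same mass bound and Jensen's inequality for $s\log s$ give
\be\label{jensen}
H_\mu(0)\le H_\mu(\tau)+\frac n2\log\frac Tt .
\ee

\step2 We claim that for $\phi\in C_c^\infty(\M)$ and $b\in\mathbb R$,
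\be\label{grad}
|\nabla P_\tau\phi|^2\le P_\tau\big(|\nabla\phi|^2-4b\tau\Delta\phi-4b^2\tau^2R\big)+2nb^2\tau .
\ee
Let $v$ be the bounded heat solution with data $\phi$ at time $t_1$. Recall that
\[
\Box|\nabla v|^2=-2|\nabla^2v|^2,\qquad\Box\Delta v=2\langle Ric,\nabla^2v\rangle,\qquad\Box R=2|Ric|^2 .
\]
For $A=1+8\sup\phi^2$ we have $\Box((A+v^2)|\nabla v|^2)\le-|\nabla v|^4$, so $|\nabla v|$ is bounded by (i). For $\delta>0$ put
\[
z=(1+\delta)|\nabla v|^2-4b\tau\Delta v-4b^2\tau^2R+2nb^2\tau .
\]
Then
\[
\Box z=-2|\nabla^2v+2b\tau Ric-bg|^2-2\delta|\nabla^2v|^2 .
\]
By (\ref{chen}), $z\le C(1+|\Delta v|)$. Hence (i) shows that $z$ is bounded above, and (ii) applies. Letting $\delta\to0$ proves (\ref{grad}).

The choice $\phi=0$ gives $P_\tau R\le n/(2\tau)$. The choice $b=0$ gives $|\nabla v|^2\le\psi$, where $\psi$ is the heat solution with data $|\nabla\phi|^2$. So $-v^2-2(t-t_1)\psi$ is a bounded subsolution, and (ii) yields
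\be\label{poin}
P_\tau(\phi^2)-(P_\tau\phi)^2\le2\tau P_\tau|\nabla\phi|^2 .
\ee
By cutoff and truncation, (\ref{poin}) holds for any smooth $\phi$ at any point where its right side is finite.

\step3 We study $H=H_\mu$ as a function of $\tau$. Write $u=u_\mu$ and
\[
I=\int\frac{|\nabla u|^2}u,\qquad S=\int Ru,\qquad F=I+S .
\]
By Step 2, $Ru$ is integrable. For $0<\e<1$ put
\[
\Phi(u)=\e\log\e-(u+\e)\log(u+\e),\qquad H^\e=\int\Phi(u),\qquad I^\e=\int\frac{|\nabla u|^2}{u+\e}.
\]
As $\e\to0$, we have $H^\e\to H\in(-\infty,\infty]$ and $I^\e\to I$. Since
\[
\Box^*\Phi(u)=\frac{|\nabla u|^2}{u+\e}+R\big(u-\e\log(1+u/\e)\big),
\]
(iii) shows that $H^\e$ is locally absolutely continuous, that $I^\e<\infty$ for almost every $\tau$, and that
\be\label{He}
\partial_\tau H^\e=I^\e+\int R\big(u-\e\log(1+u/\e)\big).
\ee

Fix such a $\tau$. Let $\phi=-\log(1+u/\e)$, and let $\chi_k\uparrow1$ be smooth spatial cutoffs with $|\nabla\chi_k|\le1/k$. Apply (\ref{grad}) to $\chi_k\phi$, integrate against $\mu$, and integrate the Laplacian term by parts. The terms containing $\nabla\chi_k$ tend to $0$, because $\phi$ is bounded and $\phi^2(u+\e)\le Cu$. As $u|\nabla\phi|^2\le|\nabla u|^2/(u+\e)=-\langle\nabla\phi,\nabla u\rangle$, we obtain
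\be\label{key}
\limsup_{k\to\infty}\int|\nabla P_\tau(\chi_k\phi)|^2d\mu\le(1-4b\tau)I^\e-4b^2\tau^2S+2nb^2\tau .
\ee
For $b=1/(2\tau)$ this says $I^\e+S\le n/(2\tau)$. Letting $\e\to0$, we find that for almost every $\tau$,
\be\label{F}
-\frac n{2t}\le F\le\frac n{2\tau},\qquad I\le\frac n{2\tau}+\frac n{2t}.
\ee
Dominated convergence in (\ref{He}) now gives $H(\tau_2)=H(\tau_1)+\int_{\tau_1}^{\tau_2}F\,d\tau$.

We also check that $\N\le0$ in this generality. Take $\mu=\delta_x$ and a small ball $\Omega$ about $x$. Let $\xi$ be smooth, equal to $d(x,\cdot,T)^2$ on $\Omega$, positive off $\Omega$, and constant outside a compact set. Since $\partial_\tau\int\xi u=\int u\Delta\xi\to2n$ as $\tau\to0$, we have $\int\xi u=2n\tau+o(\tau)$ and $\int_{\M\setminus\Omega}u=O(\tau)$. On $\Omega$ use $-u\log u\le-u\log q+q-u$ with $q=(4\pi\tau)^{-n/2}e^{-\xi/(4\tau)}$. Off $\Omega$ use $\Phi(u)\le|\log\e|\,u$. For fixed $\e$ this gives
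\[
H^\e(\tau)\le\frac n2\log(4\pi e\tau)+o(1),\qquad\tau\to0 .
\]
By (\ref{He}), $\partial_\tau H^\e\le\frac n{2\tau}+\frac n{2t}\int\e\log(1+u/\e)$. The last integral is at most $1$ and tends to $0$ with $\e$. Integrating from $\tau=0$ and letting $\e\to0$ gives $\N\le0$.

\step4 Now we move the measure. Let $\mu\ne\delta_x$ and $L^2=\int d(x,y,T)^2d\mu(y)$. Choose, measurably in $y$, minimal $g(T)$ geodesics $\gamma_y:[0,L]\to\M$ from $x$ to $y$, so that $\int|\dot\gamma_y|^2d\mu=1$. Let $\mu^a$ be the image of $\mu$ under $y\mapsto\gamma_y(a)$. The quantities of Step 3, formed with $\mu^a$, are now functions of $(a,\tau)$.

By Step 1, $a\mapsto u(\cdot,\tau)$ is continuously differentiable in $L^1$, and $\int\partial_au=0$. With $\phi$ as above,
\[
\partial_aH^\e=\int\phi\,\partial_au=\lim_{k\to\infty}\int\big\langle\nabla P_\tau(\chi_k\phi)(\gamma_y(a)),\dot\gamma_y(a)\big\rangle\,d\mu(y).
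\]
By Cauchy--Schwarz, $(\partial_aH^\e)^2$ is almost everywhere bounded by the right side of (\ref{key}). Taking $b=0$ and using (\ref{F}), we see that the $H^\e$ are Lipschitz in $a$, uniformly in $\e$ and locally uniformly in $\tau$. Since $H(0,\tau)<\infty$, the limit $H$ is finite and locally Lipschitz on $[0,L]\times(0,T)$. Let $\e\to0$ and use (\ref{chen}). Almost everywhere, $H_\tau=F$ and, for all $b$,
\begin{align*}
H_a^2&\le(1-4b\tau)F-(1-2b\tau)^2S+2nb^2\tau\\
&\le(1-4b\tau)\Big(F+\frac n{2t}\Big)+\frac{2n\tau T}t\,b^2 .
\end{align*}
Minimizing in $b$, we arrive at
\be\label{HJ}
H_a^2\le\frac{2t\tau}{nT}\Big(\frac n{2\tau}-H_\tau\Big)\Big(\frac n{2t}+H_\tau\Big).
\ee

\step5 It remains to integrate (\ref{HJ}). Put $Q=e^{2H/n}/(4\pi e)$ and $\theta=(2nT)^{-1/2}$. By (\ref{F}), $Q-\tau Q_\tau$ and $Q+tQ_\tau$ are nonnegative, and (\ref{HJ}) says that $Q_a^2$ is at most $4\theta^2$ times their product. So for any $\lambda=\lambda(a)>0$,
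\be\label{lin}
Q_a\le\theta\lambda(Q-\tau Q_\tau)+\theta\lambda^{-1}(Q+tQ_\tau).
\ee
Let $\alpha(a),\beta(a)$ be positive solutions of $\alpha'=\theta\beta$, $\beta'=\theta\alpha$, and choose $\lambda=\beta/\alpha$. Then $\bar Q=t\alpha^2+\tau\beta^2$ satisfies (\ref{lin}) with equality. Hence, almost everywhere,
\[
\big(\partial_a+\theta(\lambda\tau-t/\lambda)\partial_\tau\big)(Q-\bar Q)\le\theta(\lambda+1/\lambda)(Q-\bar Q).
\]
The coefficient of $\partial_\tau$ is negative at $\tau=0$ and positive at $\tau=T$. So the integral curves, followed backward in $a$, stay in $0<\tau<T$ and reach $a=0$. By Fubini's theorem, Gronwall's lemma applies along almost every curve. By continuity, $Q\le\bar Q$ everywhere, provided this holds at $a=0$.

Fix $\sigma\in(0,T)$. We have $Q(0,\tau)=\tau e^{2\N(\tau)/n}$. As $\tau$ increases, $Q(0,\tau)/\tau$ does not increase and $Q(0,\tau)/t$ does not decrease. Treating $\tau\ge\sigma$ and $\tau\le\sigma$ separately, we get
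\[
Q(0,\tau)\le e^{2\N(\sigma)/n}\Big(\frac\sigma{T-\sigma}\,t+\tau\Big).
\]
So we may take $\beta(0)=e^{\N(\sigma)/n}$ and $\alpha(0)=\beta(0)\sqrt{\sigma/(T-\sigma)}$, and conclude that $Q(L,\tau)\le t\alpha(L)^2+\tau\beta(L)^2$. Letting $\sigma\to0$ and using $\N\le0$ gives
\be\label{shannon}
H_\mu(\tau)\le\frac n2\log\Big(4\pi e\big(\tau+T\sinh^2\theta L\big)\Big).
\ee
Alternatively, keep $\sigma$ fixed and let $\mu$ be the normalized volume measure of $B(x,r,T)$. Then $L\le r$ and $H_\mu(0)=\log|B(x,r,T)|_{g(T)}$. Letting $\tau\to0$ and using (\ref{jensen}),
\be\label{ball}
|B(x,r,T)|_{g(T)}\le e^{\N(\sigma)}(4\pi eT)^{n/2}\Big(\sinh\theta r+\sqrt{\frac\sigma{T-\sigma}}\cosh\theta r\Big)^n .
\ee
As $\sigma\to0$, this yields the bound $(2\pi e/n)^{n/2}(\theta^{-1}\sinh\theta r)^n$. By Stirling's formula, $(2\pi e/n)^{n/2}\le\sqrt{\pi n}\,e^{1/(6n)}\omega_n\le2\sqrt n\,\omega_n$. Since $\sinh s\le se^{s^2/6}$, part (a) follows.
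\end{proof}

\begin{proof}[Proof of part (b)]
In this part $C$ depends only on $n$. By scaling, let $T=1$. If $r^2\le1/2$, take $\sigma=r^2$ in (\ref{ball}) and use $V_1(r)\ge\omega_nr^n$. If $r^2>1/2$, then $V_1(r)\ge C^{-1}e^{hr}$ with $h=\sqrt{(n-1)/2}$. For integers $k\ge0$ let $B_k$ be the closed $g(1)$ ball of radius $k$ about $x$, and put
\[
\Gamma_k=\sup\{H_\mu(1/2):\ \operatorname{supp}\mu\subset B_k\}.
\]
This is finite by (\ref{shannon}), and $\Gamma_0=\N(1/2)+\frac n2\log(2\pi e)$. By (\ref{jensen}), $\log|B(x,r,1)|_{g(1)}\le\Gamma_{\lceil r\rceil}+\frac n2\log2$. So it suffices to prove
\be\label{goal}
\Gamma_k\le\Gamma_0+hk+C .
\ee
Given any $k_0$, choose $N$ to maximize $\Gamma_k-hk$ over $0\le k\le k_0$. We need only prove (\ref{goal}) for $k=N$, and we may assume $N\ge1$. The choice of $N$ gives
\be\label{record}
\Gamma_k\le\Gamma_N-h(N-k),\qquad0\le k\le N .
\ee
Fix $\mu$ supported in $B_N$ with $H_\mu(1/2)\ge\Gamma_N-1$, and write $u=u_\mu$. Define $\gamma_y$ and $\mu^a$ as before, but with parameter interval $[0,N]$, so that $|\dot\gamma_y|\le1$. Put
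\[
v_0=u_{\delta_x},\qquad v_k=\int_{k-1}^ku_{\mu^a}\,da\quad(1\le k\le N),\qquad w=u+v_0+\dots+v_N .
\]
Each $v_k$ has the form $u_{\mu'}$ with $\mu'$ supported in $B_k$. By (\ref{F}), every $\mu'$ satisfies
\be\label{ell}
|H_{\mu'}(\tau)-H_{\mu'}(1/2)|\le\ell(\tau):=\frac n2\Big|\log\frac\tau t\Big| .
\ee

\step1 We first prove the flux estimate
\be\label{flux}
\int_0^1\Big(-H_{\delta_x}(\tau)-\int u\log w\Big)d\tau\le h(N+2).
\ee
On vector fields let $D_tX=\partial_tX-Ric(X)$, which is compatible with $g(t)$. Exhaustion by Dirichlet problems gives a heat kernel for $D_tX=\Delta X$, and by Kato's inequality its norm is at most $K$. Let $\vec P_\tau$ be the corresponding operator. For $\phi\in C_c^\infty(\M)$ we have $\nabla P_\tau\phi=\vec P_\tau\nabla\phi$. Indeed, both sides come from bounded solutions with the same data, and (ii) applies to the squared norm of their difference.

Define a vector field $j(\cdot,\tau)$ by requiring, for all compactly supported $X$,
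\[
\int\langle j,X\rangle=\int\!\int_0^N\big\langle\vec P_\tau X(\gamma_y(a)),\dot\gamma_y(a)\big\rangle\,da\,d\mu(y).
\]
Then $j$ is a smooth solution of the adjoint equation $-D_tj=\Delta j-Rj$, and $|j|\le v_1+\dots+v_N$. Taking $X=\nabla\phi$ shows that
\[
\dv j=v_0-u .
\]
Regard $(j,v_0)$ as a section of $T\M\oplus\mathbb R$. Let $\rho$ be its norm and let $E=(Y,Y_0)=(j,v_0)/\rho$. Then
\[
0<v_0\le\rho\le v_0+\dots+v_N,\qquad\Box^*\rho=-\rho|\nabla E|^2 .
\]
Put $m(\tau)=\int\rho\le N+1$. By (iii) applied to $-\rho$, the function $m$ is locally absolutely continuous and $m'=-\int\rho|\nabla E|^2$.

The gain of one dimension comes from $|E|=1$. In an orthonormal frame $\{f_i\}$,
\[
\dv Y=\sum_i\big\langle\nabla_iE,\,(f_i,0)-Y^iE\big\rangle,\qquad\sum_i|(f_i,0)-Y^iE|^2=n-1+Y_0^2 .
\]
Also $\int\rho Y_0^2\le\int v_0=1$. By Cauchy--Schwarz, $\rho\,\dv Y$ is integrable for almost every $\tau$, and $D=\int\rho\,\dv Y$ satisfies $D^2\le-(n-1)(m+1)m'$. Therefore
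\be\label{D}
\int_0^1|D|\,d\tau\le\Big(\int_0^1D^2d\tau\Big)^{1/2}\le h(N+2).
\ee

Fix such a $\tau$ and let $\e>0$. Using $\langle Y,\nabla\rho\rangle=\dv j-\rho\,\dv Y$, we compute
\[
\dv\big(j\log(\rho+\e)\big)=(v_0-u)\log(\rho+\e)+\frac\rho{\rho+\e}\,(v_0-u-\rho\,\dv Y).
\]
The field and its divergence are integrable and the slice is complete, so the divergence has integral zero. Since $\int(v_0-u)=0$ and $v_0\le\rho\le w$,
\[
D=\lim_{\e\to0}\int(v_0-u)\log(\rho+\e)\ge-H_{\delta_x}(\tau)-\int u\log w .
\]
The last integral is finite because $w$ is bounded and $w\ge u$. Together with (\ref{D}), this proves (\ref{flux}).

\step2 Next we need a tail bound. Let $v=u_{\mu'}$ with $\mu'$ supported in $B_k$. We claim that for almost every $\tau$,
\be\label{tail}
\int(-\log v-\Gamma_k)_+^2\,v\le\Lambda^2,\qquad\Lambda(\tau):=\ell(\tau)+\sqrt2+\sqrt{n/t}.
\ee
Put $f=-\log v$ and $\psi=P_\tau f$. By (\ref{poin}) and (\ref{F}),
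\[
\int P_\tau\big((f-\psi(z))^2\big)(z)\,d\mu'(z)\le2\tau\int\frac{|\nabla v|^2}v\le\frac nt .
\]
Suppose that $\{\psi>\Gamma_k+\ell+s\}$ has $\mu'$ measure $p>0$. Let $\mu''$ be the normalized restriction of $\mu'$ to this set. Then $u_{\mu''}\le v/p$, so by (\ref{ell}),
\[
\Gamma_k+\ell\ge H_{\mu''}(\tau)\ge\int\psi\,d\mu''+\log p\ge\Gamma_k+\ell+s+\log p .
\]
Thus $p\le e^{-s}$, and $\int(\psi-\Gamma_k-\ell)_+^2d\mu'\le2$. The triangle inequality gives (\ref{tail}).

\step3 Finally we bound $\int u\log w$ independently of the number of terms in $w$. The function $\Xi(s)=\min\{s,(e^{-\Gamma_N}s)^{1/2}\}$ is concave and vanishes at $0$, so it is subadditive. Let $k=N-i$ with $i\ge1$. Where $-\log v_k-\Gamma_k\le hi/2$, (\ref{record}) gives $\Xi(v_k)\le e^{-hi/4}v_k$. By (\ref{tail}), the integral of $v_k$ over the remaining set is at most $4\Lambda^2/(hi)^2$. Both bounds are summable in $i$, and $u$ and $v_N$ contribute at most $1$ each. Hence
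\[
\int\Xi(w)\le C\Lambda^2 .
\]
Put $Z=\Gamma_N+\log w$ and $Z_-=\max\{-Z,0\}$, so that $\log\Xi(w)=-\Gamma_N+\frac12Z-\frac12Z_-$. By Jensen's inequality, $\int u\log\Xi(w)\le-H_\mu(\tau)+\log\int\Xi(w)$. That is,
\[
\frac12\int uZ\le\Gamma_N-H_\mu(\tau)+\frac12\int uZ_-+\log\int\Xi(w).
\]
Here $\Gamma_N-H_\mu(\tau)\le1+\ell$. Since $w\ge u$, (\ref{tail}) gives $\int uZ_-\le\Lambda$. We conclude that
\[
\int u\log w\le-\Gamma_N+C\Lambda .
\]
Substitute this and $H_{\delta_x}(\tau)\le\Gamma_0+\ell$ into (\ref{flux}). As $\Lambda$ is integrable on $(0,1)$, we obtain $\Gamma_N-\Gamma_0\le hN+C$. This proves (\ref{goal}) and part (b).
\end{proof}

\begin{proof}[Proof of part (c)]
We apply the above on $(T-T',T]$ and let $T'\to\infty$. Part (a) gives the bound for balls, and (\ref{chen}) gives $R\ge0$. If $\mu$ has bounded density, then (\ref{jensen}) and (\ref{shannon}) become
\be\label{anc}
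H_\mu(0)\le H_\mu(\tau)\le\frac n2\log\Big(4\pi e\Big(\tau+\frac{L^2}{2n}\Big)\Big),\qquad\tau>0 .
\ee
Let $q=(4\pi s)^{-n/2}e^{-d(x,\cdot,T)^2/(4s)}$, and let $\Theta_r$ be its integral over $B(x,r,T)$. Let $\mu_r$ have density $q/\Theta_r$ on that ball, and write its second moment as $L^2=2ns\,p_r$. Then
\[
H_{\mu_r}(0)=\log\Theta_r+\frac n2\log(4\pi s)+\frac n2\,p_r .
\]
Letting $\tau\to0$ in (\ref{anc}) gives
\[
\log\Theta_r\le\frac n2(1+\log p_r-p_r)\le0 .
\]
Hence $\int q\le1$.

Suppose that $\int q=1$. Then $p_r\to1$ as $r\to\infty$. So $H_{\mu_r}(0)\to\frac n2\log(4\pi es)$, and $\int|\nabla q|^2/q=n/(2s)$. The functions $u_{\mu_r}$ converge, locally smoothly for $\tau>0$, to the minimal solution $u$ of $\Box^*u=0$ with terminal value $q$. Let $F=\int(|\nabla u|^2/u+Ru)$. By Step 3 of part (a), (\ref{anc}) and Fatou's lemma,
\[
\int_0^\tau F\,d\tau'\le\frac n2\log\Big(1+\frac\tau s\Big)\le\frac{n\tau}{2s}.
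\]
As $\tau\to0$, $u\to q$ locally uniformly. Lower semicontinuity of the Dirichlet integral of $\sqrt u$ gives $\liminf_{\tau\to0}F\ge n/(2s)+\int Rq$. Hence $R(\cdot,T)=0$. The strong maximum principle for $\Box R=2|Ric|^2$ shows that the flow is Ricci flat and static. By Bishop's comparison theorem, $\int q=1$ now forces every ball about $x$ to have Euclidean volume, so the manifold is $\mathbb R^n$. The converse is clear.
\end{proof}

\begin{proof}[Proof of part (d)]
The metrics $\tilde g(\tilde t)=e^{-t}g(t)$, $\tilde t=(1-e^{-t})/2$, form a Ricci flow. After parabolic scaling by $e^t$, we see that $g(t)$ is the final slice of a Ricci flow of duration $T=(e^t-1)/2$. If $r^2\le4T$, part (a) gives
\[
|B(x,r,t)|_{g(t)}\le2e^{1/3}\sqrt n\,\omega_nr^n\le3\sqrt n\,\omega_nr^n .
\]
If $r^2>4T$, the same bound holds as soon as $t$ is so large that $V\le3\sqrt n\,\omega_n(4T)^{n/2}$.
\end{proof}

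\begin{thebibliography}{BCG}

\bibitem[B]{B} R. H. Bamler, {\it Entropy and heat kernel bounds on a Ricci flow background}, arXiv:2008.07093.

\bibitem[BCG]{BCG} G. Besson, G. Courtois and S. Gallot, {\it Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995).

\bibitem[BGG]{BGG} F. Bolley, I. Gentil and A. Guillin, {\it Dimensional contraction via Markov transportation distance}, J. Lond. Math. Soc. 90 (2014).

\bibitem[C]{C} B.-L. Chen, {\it Strong uniqueness of the Ricci flow}, J. Differential Geom. 82 (2009).

\bibitem[CW]{CW} X. Chen and B. Wang, {\it On the conditions to extend Ricci flow (III)}, Int. Math. Res. Not. (2013).

\bibitem[FH]{FH} M. Flaim and E. Hupp, {\it On a parabolic curvature lower bound generalizing Ricci flows}, arXiv:2507.05032.

\bibitem[HN]{HN} H.-J. Hein and A. Naber, {\it New logarithmic Sobolev inequalities and an $\e$-regularity theorem for the Ricci flow}, Comm. Pure Appl. Math. 67 (2014).

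\bibitem[HP]{HP} S. Huang and Z. Peng, {\it Local entropy and pseudolocality for complete Ricci flows}, arXiv:2612.05623.

\bibitem[KP]{KP} K. Kuwada and R. Philipowski, {\it Non-explosion of diffusion processes on manifolds with time-dependent metric}, Math. Z. 268 (2011).

\bibitem[KS]{KS} E. Kopfer and K.-T. Sturm, {\it Heat flow on time-dependent metric measure spaces and super-Ricci flows}, Comm. Pure Appl. Math. 71 (2018).

\bibitem[LW]{LW} Y. Li and B. Wang, {\it Heat kernel on Ricci shrinkers (II)}, Acta Math. Sci. 44 (2024).

\bibitem[P]{P} G. Perelman, {\it The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[T]{T} P. Topping, {\it $\mathcal L$-optimal transportation for Ricci flow}, J. Reine Angew. Math. 636 (2009).

\bibitem[WW]{WW} J. Wang and Y. Wang, {\it Rigidity and $\e$-regularity theorems of Ricci shrinkers}, arXiv:2308.06560.

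\bibitem[Z]{Z} Q. S. Zhang, {\it Bounds on volume growth of geodesic balls under Ricci flow}, Math. Res. Lett. 19 (2012).

\end{thebibliography}

\end{document}
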